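\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\sfe{\mathbb{S}^{n-1}}
\def\C{\mathcal{C}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\I{\mathcal{I}}
\def\H{\mathcal{H}}

\begin{document}
\title[Mixed volumes of compact sets]{Mixed volumes of arbitrary compact sets\\
and the Brunn--Minkowski inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 52A39, 52A40; secondary: 52A22, 28A75}
\keywords{Brunn--Minkowski inequality, non-convex set, mixed volume, zonoid,
projection, chord integral}

\begin{abstract}
By Cauchy's formula, the surface area of a convex body in $\R^n$ is a multiple of
the mean volume of its projections to hyperplanes. This mean is defined for every
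compact set. We prove that it satisfies the Brunn--Minkowski inequality with
exponent $1/(n-1)$ on all compact sets, for any non-negative weight on the
directions. Among continuous weights of arbitrary sign, the inequality singles out
the mixed volumes with a zonoid. The result extends to chord integrals of order
$q\in[0,2]$. For projections of dimension $k$ and discrete weights, we give a
necessary and sufficient condition for the inequality. It shows that the theorem
has no counterpart for general weights when $2\le k\le n-2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\C^n$ be the family of non-empty compact subsets of $\R^n$, $n\ge2$. We study
functionals $\F:\C^n\to\R$ given by
\begin{equation}\label{F}
\F(A)=\int_{\sfe}\H^{n-1}(A|u^\perp)\,\mu(du)\,,
\end{equation}
where $\mu$ is a finite Borel measure on the unit sphere, $\H^j$ is the
$j$-dimensional Hausdorff measure, and $A|u^\perp$ is the orthogonal projection
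(the {\it shadow}) of $A$ on $u^\perp$. For $A_0,A_1\in\C^n$ and $t\in[0,1]$ we
always write $A_t=(1-t)A_0+tA_1$.

For a convex body $K$, Cauchy's projection formula gives
\begin{equation}\label{Fconvex}
\F(K)=\int_{\sfe}f(v)\,{\rm S}_{n-1}(K,dv)\,,\qquad
f(v)=\frac12\int_{\sfe}|(u,v)|\,\mu(du)\,,
\end{equation}
where ${\rm S}_{n-1}(K,\cdot)$ is the area measure. If $\mu\ge0$, then $f$ is the
support function of a zonoid $Z$ and $\F(K)$ is the mixed volume $nV(K[n-1],Z)$.
Spherical Lebesgue measure gives a multiple of the surface area. The
Aleksandrov--Fenchel inequality then implies that
\begin{equation}\label{BM}
\F(A_t)^{1/(n-1)}\ge(1-t)\F(A_0)^{1/(n-1)}+t\,\F(A_1)^{1/(n-1)}
\end{equation}
whenever $A_0$ and $A_1$ are convex (see \cite[Chapter 7]{Schneider}). A weaker
form, which makes sense for functionals of any sign, is
\begin{equation}\label{min}
\F(A_t)\ge\min\{\F(A_0),\F(A_1)\}\,.
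\end{equation}
Colesanti, Hug and Saor\'{\i}n G\'omez \cite{CHS} asked for general conditions
under which a functional satisfies an inequality of this kind. They proved that,
for $n\ge3$ and continuous $f$, the integral in \eqref{Fconvex} satisfies
\eqref{min} on convex bodies exactly when $f$ is a support function. Integrals
against area measures of lower order are treated in \cite{CHS2}, and a non-convex
reference function is allowed in \cite{BO}. In these papers the sets being added
are convex.

For the volume, convexity plays no role: by Lusternik's theorem, the classical
Brunn--Minkowski inequality holds for all compact sets (see \cite{Gardner}).
The same was recently shown for the $p$-capacity \cite{Akman}. It is natural to ask
whether the next inequality of the theory, the one for the surface area, has such
an extension. The perimeter will not do, since adding a small ball can reduce it
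drastically. The mean shadow \eqref{F} is the natural substitute, but
applying Lusternik's theorem in each hyperplane is not enough, because Minkowski's
integral inequality then points the wrong way. That argument only covers power
means of the shadows with exponent at most $1/(n-1)$, such as the harmonic and
affine quermassintegrals \cite{Hadwiger,Lutwak}. Our main result says that
convexity is nevertheless unnecessary.

\begin{theorem}\label{thm shadows}
Let $n\ge2$ and let $\mu$ be a finite non-negative Borel measure on $\sfe$. Then
the functional \eqref{F} satisfies \eqref{BM} for all $A_0,A_1\in\C^n$ and
$t\in[0,1]$.
\end{theorem}

In $\R^3$, therefore, the volume, the mean area of the shadows on planes and the
mean measure of the shadows on lines all satisfy their Brunn--Minkowski
inequalities for arbitrary compact sets. The proof does not use the
Aleksandrov--Fenchel inequality, so it also gives an elementary proof of
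\eqref{BM} for the surface area of convex bodies.

On compact sets, the characterization in \cite{CHS} takes the following form.

\begin{theorem}\label{thm char}
Let $n\ge2$, let $g\in C(\sfe)$ be even, and define $\F$ by \eqref{F} with
$\mu=g\,\H^{n-1}$. Then $\F$ satisfies \eqref{min} on $\C^n$ if and only if
$g\ge0$, that is, if and only if the function $f$ in \eqref{Fconvex} is the support
function of a zonoid.
\end{theorem}

The two descriptions agree because an even signed measure is determined by its
cosine transform. For $n\ge3$ there are sign-changing $g$ for which $f$ is a
support function (see \cite[\S3.5]{Schneider}). For these, \eqref{BM} holds on
convex bodies and fails on compact sets.

Theorem \ref{thm shadows} is the endpoint of a scale of inequalities. For $q\ge0$,
$u\in\sfe$ and $A\in\C^n$ put
$$
I_q(A,u)=\int_{A|u^\perp}\H^1\bigl(A\cap(x+\R u)\bigr)^q\,\H^{n-1}(dx)\,,\qquad
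\I_q(A)=\int_{\sfe}I_q(A,u)\,\mu(du)\,,
$$
with $0^0=1$. Thus $\I_0=\F$, and $\I_1$ is a multiple of the volume. When $\mu$ is
Lebesgue measure, $\I_q$ is a multiple of the {\it chord integral} of order $q$; see
\cite{LXYZ}.

\begin{theorem}\label{thm chords}
Let $n\ge2$, $0\le q\le2$ and $d=n-1+q$, and let $\mu$ be a finite non-negative
Borel measure on $\sfe$. Then, for all $A_0,A_1\in\C^n$ and $t\in[0,1]$,
\begin{equation}\label{BMq}
\I_q(A_t)^{1/d}\ge(1-t)\,\I_q(A_0)^{1/d}+t\,\I_q(A_1)^{1/d}\,.
\end{equation}
Suppose in addition that $q>0$, $0<t<1$, $\mu$ is Lebesgue measure, and $A_0,A_1$
have positive volume. Then equality holds if and only if $A_0$ and $A_1$ are
homothetic convex bodies.
\end{theorem}

The closest earlier result is due to Liu, Lu and Sun \cite{LLS}. They prove
\eqref{BMq}, with its equality case, for the chord integrals of convex bodies in a
range of $q$ that includes $(0,1)$; see also \cite{LWZ}. These results are not used
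here. For convex bodies, we also show that \eqref{BMq} holds for all $\mu$ exactly
when $q\le3$ (Proposition \ref{prop range}).

Finally we consider mixed volumes of lower degree. For a finite non-negative Borel
measure $m$ on the Grassmannian $G(n,k)$, let
$$
\F_m(A)=\int_{G(n,k)}\H^k(A|E)\,m(dE)\,.
$$

\begin{theorem}\label{thm k}
Let $1\le k\le n-1$.
\begin{itemize}
\item[(i)] If $\dim(E\cap E')\ge k-1$ for all $E,E'$ in the support of $m$, then
$\F_m$ satisfies \eqref{BM} on $\C^n$ with the exponent $1/k$ in place of
$1/(n-1)$.
\item[(ii)] If $m$ is purely atomic and the condition in {\rm(i)} fails, then $\F_m$
does not even satisfy \eqref{min} on $\C^n$.
\end{itemize}
\end{theorem}

For instance, let $m$ be the counting measure on the coordinate subspaces. On convex
bodies $\F_m$ is then a multiple of the mixed volume $V(K[k],[0,1]^n[n-k])$, and it
satisfies the Brunn--Minkowski inequality. On compact sets it does so if and only
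if $k\in\{1,n-1\}$. So, among the degrees $2\le k\le n-1$, only the one studied in
\cite{CHS} admits a theorem for all weights.

Three cases are not settled here: the Haar measure on $G(n,k)$ for $2\le k\le n-2$,
the range $2<q\le3$ for non-convex sets, and equality in Theorem
\ref{thm shadows}.

The proof of \eqref{BMq} starts in the plane (Section \ref{s:plane}). In Section
\ref{s:proof} we show that it suffices to treat measures $\mu$ with two atoms. Two
directions lie in a plane, and slicing parallel to that plane gives the result in
every dimension. Section \ref{s:outline} explains this in the simplest case.
Theorems \ref{thm char} and \ref{thm k} are proved in Sections \ref{s:char} and
\ref{s:k}. Some measure-theoretic details are collected in the Appendix.

\section{Preliminaries}\label{s:prelim}

We write $(\cdot,\cdot)$ for the scalar product and $B^n$ for the closed unit ball
of $\R^n$. The orthogonal projection of $A$ on a subspace $E$ is $A|E$. Our
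reference for convex bodies is \cite{Schneider}.

\subsection{Shadows and chords}

For $A\in\C^n$, $u\in\sfe$ and $x\in u^\perp$, let
$X_uA(x)=\H^1(A\cap(x+\R u))$. The functional $I_q(\cdot,u)$ is translation
invariant, increasing under inclusion, and homogeneous of degree $n-1+q$. It is
positive on sets with interior points. For $q>0$ it is positive exactly on the sets
of positive volume. We put $I_q(\emptyset,u)=0$.

By Lemma \ref{lem meas}, the function $u\mapsto I_q(A,u)$ is bounded and Borel
measurable, and
\begin{equation}\label{outer}
I_q(A+\epsilon B^n,u)\downarrow I_q(A,u)\,,\qquad
\H^k\bigl((A+\epsilon B^n)|E\bigr)\downarrow\H^k(A|E)
\qquad\text{as }\epsilon\downarrow0\,.
\end{equation}
Moreover,
$$
(1-t)(A_0+\epsilon B^n)+t(A_1+\epsilon B^n)=A_t+\epsilon B^n\,.
$$
By dominated convergence, it is therefore enough to prove \eqref{BMq} and Theorem
\ref{thm k}(i) for sets with interior points.

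\subsection{Means and integral inequalities}

For $\alpha,\beta>0$, $p\ne0$ and a given $t\in(0,1)$, let
$$
M_p(\alpha,\beta)=\bigl((1-t)\alpha^p+t\beta^p\bigr)^{1/p}.
$$
This mean is homogeneous of degree one in $(\alpha,\beta)$ and increasing in $p$.

The classical Brunn--Minkowski inequality holds for all non-empty compact sets. If
$n\ge2$ and both sets have positive volume, equality holds only for homothetic
convex bodies (see \cite{HM} and \cite[\S8]{BZ}). We also need two results on
non-negative integrable functions $f_0,f_1,h$ on $\R^N$ with $\int f_0>0$ and
$\int f_1>0$.

\begin{lemma}[Borell \cite{Borell}, Brascamp and Lieb \cite{BL}]\label{lem BBL}
Let $p>0$. If $h((1-t)x+ty)\ge M_p(f_0(x),f_1(y))$ whenever $f_0(x)f_1(y)>0$, then
$$
\int h\ge M_{p/(1+Np)}\Bigl(\int f_0,\int f_1\Bigr).
$$
\end{lemma}

\begin{lemma}[Dubuc \cite{Dubuc}]\label{lem Dubuc}
If $h((1-t)x+ty)\ge f_0(x)^{1-t}f_1(y)^t$ for all $x,y$, and
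$\int f_0=\int f_1=\int h$, then each of $f_0$ and $f_1$ agrees almost everywhere
with a translate of $h$.
\end{lemma}

\section{The $2$-dimensional case}\label{s:plane}

The point of the next lemma is that its normalization does not depend on the
direction. The proof uses the monotone parametrization from the proof of the
Brunn--Minkowski inequality by Henstock and Macbeath \cite{HM}.

\begin{lemma}\label{lem plane}
Let $0<q\le2$ and $t\in(0,1)$, and let $A_0,A_1\in\C^2$ have the same area $a>0$.
Then, for every $u\in\mathbb S^1$,
\begin{equation}\label{arith}
I_q(A_t,u)\ge(1-t)I_q(A_0,u)+t\,I_q(A_1,u)\,.
\end{equation}
For $q=0$ this holds for all $A_0,A_1\in\C^2$.
\end{lemma}

\begin{proof}
For $q=0$, \eqref{arith} is the Brunn--Minkowski inequality in the line $u^\perp$.
Let $q>0$, identify $u^\perp$ with $\R$, and put $\ell_i=X_uA_i$ for $i=0,1,t$.
Both $\ell_0$ and $\ell_1$ have integral $a$. For $i=0,1$ and $0<s<a$, let $x_i(s)$
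be the smallest $x$ with $\int_{-\infty}^x\ell_i=s$, and set
$$
\alpha(s)=\ell_0(x_0(s))\,,\qquad\beta(s)=\ell_1(x_1(s))\,.
$$
By Lemma \ref{lem param}, for almost every $s$ we have $\alpha,\beta>0$,
$x_0'=1/\alpha$ and $x_1'=1/\beta$. Furthermore,
\begin{equation}\label{ends}
I_q(A_0,u)=\int_0^a\alpha^{q-1}\,ds\,,\qquad I_q(A_1,u)=\int_0^a\beta^{q-1}\,ds\,.
\end{equation}

The function $x_t=(1-t)x_0+tx_1$ is strictly increasing, and
$x_t'=1/M_{-1}(\alpha,\beta)$ almost everywhere. The section of $A_t$ over $x_t(s)$
contains the Minkowski combination of the sections of $A_0$ over $x_0(s)$ and of
$A_1$ over $x_1(s)$. Hence $\ell_t(x_t)\ge M_1(\alpha,\beta)$ almost everywhere, by
the one-dimensional Brunn--Minkowski inequality. Lemma \ref{lem param}(ii) now gives
\begin{equation}\label{middle}
I_q(A_t,u)\ge\int_0^a\ell_t(x_t)^q\,x_t'\,ds
\ge\int_0^a\frac{M_1(\alpha,\beta)^q}{M_{-1}(\alpha,\beta)}\,ds\,.
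\end{equation}
In view of \eqref{ends} and \eqref{middle}, it remains to check that
\begin{equation}\label{means}
(1-t)\alpha^{q-1}+t\beta^{q-1}\le\frac{M_1^q}{M_{-1}}\,.
\end{equation}
For $q=1$ this says that $M_{-1}\le M_1$. For $q\ne1$ the left-hand side equals
$M_{q-1}^{q-1}$. If $1<q\le2$, then $M_{q-1}\le M_1$, so
$$
M_{q-1}^{q-1}\le M_1^{q-1}\le M_1^q/M_{-1}\,.
$$
If $0<q<1$, then $M_{q-1}\ge M_{-1}$ and the exponent $q-1$ is negative, so
$$
M_{q-1}^{q-1}\le M_{-1}^{q-1}\le M_1^q/M_{-1}\,.\qedhere
$$
\end{proof}

\begin{prop}\label{prop plane}
Let $0\le q\le2$, $u,v\in\mathbb S^1$ and $b,c\ge0$, and put
$\G=b\,I_q(\cdot,u)+c\,I_q(\cdot,v)$. Let $A_0,A_1\in\C^2$, and assume that both
have positive area if $q>0$. Then, for $t\in(0,1)$,
\begin{equation}\label{BMplane}
\G(A_t)^{1/(q+1)}\ge(1-t)\,\G(A_0)^{1/(q+1)}+t\,\G(A_1)^{1/(q+1)}\,.
\end{equation}
\end{prop}

\begin{proof}
For $q=0$ this follows at once from Lemma \ref{lem plane}. Let $q>0$ and write
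$A_i=r_i\bar A_i$, where $r_i>0$ and $\bar A_i$ has area one. With
$r=(1-t)r_0+tr_1$ and $\tau=tr_1/r$ we have
$A_t=r\bigl((1-\tau)\bar A_0+\tau\bar A_1\bigr)$. We apply Lemma \ref{lem plane} in
both directions, and then use the concavity of $s\mapsto s^{1/(q+1)}$, to get
\begin{align*}
\G(A_t)^{1/(q+1)}
&\ge r\bigl((1-\tau)\G(\bar A_0)+\tau\,\G(\bar A_1)\bigr)^{1/(q+1)}\\
&\ge r(1-\tau)\,\G(\bar A_0)^{1/(q+1)}+r\tau\,\G(\bar A_1)^{1/(q+1)}\,.
\end{align*}
Since $r(1-\tau)=(1-t)r_0$ and $r\tau=tr_1$, homogeneity gives \eqref{BMplane}.
\end{proof}

\section{Proof of Theorems \ref{thm shadows} and \ref{thm chords}}\label{s:proof}

\subsection{Outline of the proof in a simplified case}\label{s:outline}

Take $n=3$ and $q=0$, and let $\mu$ consist of unit masses at $e_1$ and $e_2$. Cut
$A$ by the horizontal planes $x_3=y$. Then $\F(A)=\int w_A(y)\,dy$, where $w_A(y)$
is the sum of the measures of the projections of the slice on the two horizontal
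axes. The one-dimensional Brunn--Minkowski inequality shows that $w$ is
superadditive under addition of non-empty slices. Lemma \ref{lem BBL}, with
$p=N=1$, then gives \eqref{BM}.

For three independent directions there is no such slicing. However, \eqref{BM} is a
lower bound for one linear functional of $\mu$, namely $\F(A_t)$, in terms of two
others, $\F(A_0)$ and $\F(A_1)$. A linear program with two constraints has an
optimal solution with at most two non-zero entries. So two directions are all we
need.

\subsection{Reduction to two terms}

The next lemma makes this precise, and it applies to any family of positive
functionals. It is a variant of Carath\'eodory's theorem. Similar reductions
underlie the extreme point method of Fradelizi and Gu\'edon \cite{FG} and the
pairwise criterion for compatible real-rooted polynomials \cite{CS}.

Fix $t\in(0,1)$ and $d>0$. We call $(a_0,a_1,a_2)\in[0,\infty)^3$ {\it admissible} if
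$$
a_2^{1/d}\ge(1-t)a_0^{1/d}+t\,a_1^{1/d}\,.
$$
The admissible triples form a closed cone, which is not convex for $d>1$.

\begin{lemma}\label{lem two}
Let $T\subset(0,\infty)^3$. If every non-negative linear combination of two elements
of $T$ is admissible, then every element of the closed convex cone generated by $T$
is admissible.
\end{lemma}

\begin{proof}
By closedness, it suffices to consider $w=\sum_{j=1}^N\lambda_jw^j$ with $w^j\in T$
and $\lambda_j>0$. We use induction on $N$, the case $N\le2$ being the hypothesis.

Let $N\ge3$ and write $w^j=(a_0^j,a_1^j,a_2^j)$. There is a non-zero $\eta\in\R^N$
with
$$
\sum_j\eta_ja_0^j=\sum_j\eta_ja_1^j=0\,.
$$
Replacing $\eta$ by $-\eta$ if necessary, we may assume that
$\sum_j\eta_ja_2^j\ge0$. Since all $a_0^j$ are positive, some $\eta_j$ is positive.
Let $\epsilon=\min\{\lambda_j/\eta_j:\eta_j>0\}$. Then
$w'=\sum_j(\lambda_j-\epsilon\eta_j)w^j$ is a non-negative combination of at most
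$N-1$ elements of $T$, so it is admissible. The first two coordinates of $w$ and
$w'$ agree, and the third coordinate of $w$ is at least that of $w'$. Hence $w$ is
admissible.
\end{proof}

\subsection{Proof of the inequality}\label{s:ineq}

We prove \eqref{BMq}. Its case $q=0$ is Theorem \ref{thm shadows}. We may assume
that $0<t<1$ and that $A_0$ and $A_1$ have interior points. Let
$$
T=\bigl\{\bigl(I_q(A_0,u),I_q(A_1,u),I_q(A_t,u)\bigr):u\in\sfe\bigr\}
\subset(0,\infty)^3.
$$
The triple $(\I_q(A_0),\I_q(A_1),\I_q(A_t))$ is the integral of a bounded
$T$-valued function against $\mu$, so it lies in the closed convex cone generated
by $T$. By Lemma \ref{lem two}, it is enough to prove \eqref{BMq} for
$$
\I_q=b\,I_q(\cdot,u)+c\,I_q(\cdot,v)\,,\qquad u,v\in\sfe\,,\quad b,c\ge0\,,\quad
b+c>0\,.
$$
For $n=2$ this is Proposition \ref{prop plane}, so let $n\ge3$.

Choose a two-dimensional subspace $E$ containing $u$ and $v$, and let $\G$ be the
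functional of Proposition \ref{prop plane} in the plane $E$. For $y\in E^\perp$ put
$A^y=(A-y)\cap E$. Every line parallel to $u$ or to $v$ lies in one of the planes
$E+y$. Hence Fubini's theorem gives
$$
\I_q(A)=\int_{E^\perp}\G(A^y)\,\H^{n-2}(dy)\,.
$$
Suppose that $\G(A_0^{y_0})>0$ and $\G(A_1^{y_1})>0$. Then both slices are
non-empty, and they have positive area if $q>0$. We also have
$$
A_t^{(1-t)y_0+ty_1}\supset(1-t)A_0^{y_0}+tA_1^{y_1}\,.
$$
By the monotonicity of $\G$ and Proposition \ref{prop plane},
$$
\G\bigl(A_t^{(1-t)y_0+ty_1}\bigr)\ge
M_{1/(q+1)}\bigl(\G(A_0^{y_0}),\G(A_1^{y_1})\bigr)\,.
$$
We now apply Lemma \ref{lem BBL} with $N=n-2$ and $p=1/(q+1)$. Since
$$
\frac{p}{1+Np}=\frac1{n-1+q}=\frac1d\,,
$$
this yields \eqref{BMq}. \qed

\subsection{The equality case}

Homothetic convex bodies give equality, by homogeneity and translation invariance.
Conversely, assume that equality holds under the additional hypotheses of Theorem
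\ref{thm chords}. We dilate $A_0$ and $A_1$ and change $t\in(0,1)$, as in the proof
of Proposition \ref{prop plane}, so that
\begin{equation}\label{norm}
\I_q(A_0)=\I_q(A_1)=\I_q(A_t)=1\,.
\end{equation}

Let $\phi\in C(\sfe)$. For small $|\epsilon|$ the measure $(1+\epsilon\phi)\mu$ is
non-negative, so \eqref{BMq} holds for it. The difference of the two sides is a
smooth non-negative function of $\epsilon$ which vanishes at $0$. Its derivative at
$0$ therefore vanishes. By \eqref{norm}, this means that
$$
\int_{\sfe}\phi(u)\bigl[I_q(A_t,u)-(1-t)I_q(A_0,u)-t\,I_q(A_1,u)\bigr]\,\mu(du)=0\,.
$$
The bracket is continuous in $u$ by Lemma \ref{lem meas}(iii). As $\phi$ is
arbitrary, it vanishes identically.

The continuous function $I_q(A_0,\cdot)-I_q(A_1,\cdot)$ has integral zero, so it has
a zero $u$ on the connected set $\sfe$. For this direction,
$$
I_q(A_0,u)=I_q(A_1,u)=I_q(A_t,u)>0\,.
$$
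By the one-dimensional Brunn--Minkowski inequality, the functions
$f_i=(X_uA_i)^q$, $i=0,1$, and $h=(X_uA_t)^q$ satisfy the hypotheses of Lemma
\ref{lem Dubuc} on $u^\perp$. Thus $X_uA_0$ and $X_uA_1$ agree almost everywhere
with translates of $X_uA_t$. Integrating, we see that $A_0$, $A_1$ and $A_t$ have
the same volume. So equality holds in the classical Brunn--Minkowski inequality,
and $A_0$ and $A_1$ are homothetic convex bodies. \qed

\subsection{The range of exponents}

Some upper bound on $q$ is necessary. For convex bodies we can give the exact one.

\begin{prop}\label{prop range}
Let $n\ge2$ and $q\ge0$. Inequality \eqref{BMq} holds for all convex bodies and all
finite non-negative measures $\mu$ if and only if $q\le3$.
\end{prop}

\begin{proof}
Let $\mu$ consist of unit masses at $e_1$ and $e_2$, and let $K_s$ be the coordinate
box with sides $1+s,1-s,1,\dots,1$. Then $K_0=\frac12(K_s+K_{-s})$ and
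$$
\I_q(K_{\pm s})=(1-s^2)\bigl((1+s)^{q-1}+(1-s)^{q-1}\bigr)=2+q(q-3)s^2+O(s^4)\,.
$$
So \eqref{BMq} fails for $q>3$.

Now let $2<q\le3$. For $t=1/2$ write $\alpha=\gamma(1+s)$ and $\beta=\gamma(1-s)$.
Then
$$
M_{q-1}^{q-1}\le M_2^{q-1}\le\gamma^{q-1}(1+s^2)\le\frac{\gamma^{q-1}}{1-s^2}
=\frac{M_1^q}{M_{-1}}\,.
$$
Hence \eqref{means} and \eqref{arith} hold for $t=1/2$. The proof of Proposition
\ref{prop plane} then gives \eqref{BMplane} for the value of $t\in(0,1)$ at which
$\tau=1/2$.

Let $A_0,A_1$ be planar convex bodies with interior points. The function
$t\mapsto\G(A_t)^{1/(q+1)}$ is continuous by Lemma \ref{lem meas}(iii). We apply
the previous remark to the pairs $A_{t_0},A_{t_1}$. It shows that, on every
subinterval of $[0,1]$, this function is not below its chord at some interior
point. A continuous function with this property is concave. So \eqref{BMplane}
holds for convex bodies and all $t$. Slices of convex bodies are convex, and the
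argument of Section \ref{s:ineq} applies unchanged.
\end{proof}

\section{Proof of Theorem \ref{thm char}}\label{s:char}

If $g\ge0$, then \eqref{min} follows from Theorem \ref{thm shadows}. Assume now that
$g<0$ on a non-empty open set $U\subset\sfe$ with $U=-U$.

\medskip

\noindent{\it Step 1: there is a compact set $A$ with $\F(A)<0$.} We use Falconer's
theorem on prescribed projections \cite{Falconer}. It states that, for any
measurable family of sets $G_H\subset H$, $H\in G(n,n-1)$, there is a Borel set
$S\subset\R^n$ such that $S|H$ and $G_H$ differ by an $\H^{n-1}$-null set for almost
every $H$. We take $G_{u^\perp}=B^n\cap u^\perp$ for $u\in U$, and
$G_{u^\perp}=\emptyset$ otherwise.

The set $\Omega=\{(u,x):u\in U,\ x\in S|u^\perp\}$ is analytic and has positive
measure in the bundle $\{(u,x):u\in\sfe,\ x\in u^\perp\}$. By the Jankov--von
Neumann theorem \cite[Theorem 18.1]{Kechris}, there is a measurable map
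$z:\Omega\to S$ with $z(u,x)\in x+\R u$. By Lusin's theorem, $z$ is continuous on a
compact set $\Omega_0\subset\Omega$ of positive measure. The set $A=z(\Omega_0)$ is
compact and contained in $S$. Its shadow is null for almost every $u\notin U$, and
$\int_U\H^{n-1}(A|u^\perp)\,du>0$. Hence $\F(A)<0$.

\medskip

\noindent{\it Step 2: the inequality fails.} For $R>0$ let
$\Gamma_R=\{jRe_1:j=1,\dots,2^n\}$, so that $\F(\Gamma_R)=0$. Fix $u\ne\pm e_1$. For
large $R$, the shadow of $\frac12(A+\Gamma_R)$ on $u^\perp$ consists of $2^n$
disjoint translates of $\frac12A|u^\perp$. For every $R$, its measure is at most
$2\H^{n-1}(A|u^\perp)$. By dominated convergence,
$$
\lim_{R\to\infty}\F\bigl(\tfrac12A+\tfrac12\Gamma_R\bigr)=2\F(A)<\F(A)
=\min\{\F(A),\F(\Gamma_R)\}\,.
$$
So \eqref{min} fails for large $R$. \qed

\section{Proof of Theorem \ref{thm k}}\label{s:k}

\subsection{Proof of part (i)}

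We may assume that $A_0$ and $A_1$ have interior points. We use Lemma \ref{lem two}
with $d=k$, for the triples $(\H^k(A_0|E),\H^k(A_1|E),\H^k(A_t|E))$ with $E$ in the
support of $m$. It reduces the claim to functionals of the form
$b\,\H^k(A|E)+c\,\H^k(A|E')$ with $\dim(E\cap E')\ge k-1$. Such $E$ and $E'$ are
hyperplanes of a common subspace $H$ of dimension $k+1$. Since $A|E=(A|H)|E$ and
$A|E'=(A|H)|E'$, the claim follows from Theorem \ref{thm shadows}, applied in $H$ to
$A_0|H$ and $A_1|H$. \qed

\subsection{Proof of part (ii)}

The atoms of $m$ are dense in its support, and the condition
$\dim(E\cap E')\ge k-1$ is closed. So there are atoms $E$ and $E'$ with
$r:=k-\dim(E\cap E')\ge2$. We write $m_F$ for the mass of an atom $F$.

We first violate \eqref{min} for these two atoms alone, using convex bodies. We then
remove the contribution of the other atoms, one at a time, by a version of the
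classical Venetian blind construction (cf.~\cite{Falconer}). The same blind is used
for both summands, so that it is still present in their sum.

\medskip

\noindent{\it Step 1: two atoms.} Let
$$
W=(E+E')\cap(E')^\perp\,,\qquad W'=(E+E')\cap E^\perp\,.
$$
These subspaces have dimension $r$, are orthogonal to $E\cap E'$, and satisfy
$W\cap W'=\{0\}$. Hence the projection on $E$ maps $(E\cap E')\oplus W$ bijectively
onto $E$. The same holds for $E'$ and $W'$.

Choose cubes $Q_0\subset E\cap E'$, $Q\subset W$ and $Q'\subset W'$, each of full
dimension in its subspace, and put $A_0=Q_0+Q$ and $A_1=Q_0+Q'$. After dilating $Q$
and $Q'$, we have
\begin{equation}\label{lower}
m_E\,\H^k(A_0|E)\ge1\,,\qquad m_{E'}\,\H^k(A_1|E')\ge1\,,
\end{equation}
with equality in both. Now $A_{1/2}=Q_0+\frac12Q+\frac12Q'$, and $Q'\perp E$. Thus
$m_E\,\H^k(A_{1/2}|E)=2^{-r}$, and likewise for $E'$. As $r\ge2$, it follows that
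\begin{equation}\label{upper}
\sum_{F\in\mathcal E}m_F\,\H^k(A_{1/2}|F)<\frac34
\end{equation}
for $\mathcal E=\{E,E'\}$.

\medskip

\noindent{\it Step 2: removing one more atom.} Suppose that $A_0,A_1\in\C^n$ satisfy
\eqref{lower} and \eqref{upper} for a finite set of atoms
$\mathcal E\supset\{E,E'\}$, and let $F_*\notin\mathcal E$ be another atom.

The subspace $F_*^\perp$ is contained neither in $E^\perp$ nor in $(E')^\perp$. So
it contains a vector that lies in neither of them. Starting from this vector, we add
basis vectors one at a time, each time avoiding two proper subspaces of $\R^n$. This
gives a $k$-dimensional subspace $\Pi$ with
$$
\Pi\cap E^\perp=\Pi\cap(E')^\perp=\{0\}\,,\qquad\Pi\cap F_*^\perp\ne\{0\}\,.
$$
Let $D=B^n\cap\Pi$. Then $D|E$ and $D|E'$ are neighbourhoods of the origin in $E$
and $E'$, while $\H^k(D|F_*)=0$.

Let $\epsilon>0$. By compactness there are finite sets $\Gamma_i\subset A_i$ such
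that the sets $A_i'=\Gamma_i+\epsilon D$ satisfy
$$
A_0'|E\supset A_0|E\,,\qquad A_1'|E'\supset A_1|E'\,.
$$
So \eqref{lower} holds for $A_0'$ and $A_1'$. Since $D$ is convex,
$$
A_{1/2}'=\tfrac12(\Gamma_0+\Gamma_1)+\epsilon D\subset A_{1/2}+\epsilon B^n\,.
$$
This set is a finite union of translates of $\epsilon D$, so its projection on
$F_*$ is null. By \eqref{outer}, for all small $\epsilon$ the pair $A_0',A_1'$
satisfies \eqref{upper} with $\mathcal E\cup\{F_*\}$ in place of $\mathcal E$.

\medskip

\noindent{\it Step 3: conclusion.} Let $C$ be the set $A_{1/2}$ of Step 1. Choose
$\Lambda>0$ with $\H^k((C+B^n)|F)\le\Lambda$ for all $F\in G(n,k)$. Then choose a
finite set of atoms $\mathcal E\supset\{E,E'\}$ whose complement has mass less than
$1/(4\Lambda)$. We apply Step 2 finitely many times, with values of $\epsilon$ whose
sum is at most one. This gives $A_0,A_1\in\C^n$ that satisfy \eqref{lower} and
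\eqref{upper} for this $\mathcal E$, with $A_{1/2}\subset C+B^n$. Therefore
$$
\F_m(A_{1/2})<\frac34+\frac14=1\le\min\{\F_m(A_0),\F_m(A_1)\}\,.\qed
$$

\begin{remark}
The sets constructed above are finite unions of convex bodies. The volumes of their
projections thus depend continuously on the subspace, and the violation persists for
all measures weakly close to $m$. For $2\le k\le n-2$, finitely supported measures
as in (ii) are weakly dense. So, in these degrees, \eqref{min} fails on $\C^n$ for a
weakly open and dense set of measures. In particular, it fails for some measures
with a smooth positive density.
\end{remark}

\appendix
\section{}

\subsection{Measurability and continuity}

\begin{lemma}\label{lem meas}
Let $A\in\C^n$ and $q\ge0$.
\begin{itemize}
\item[(i)] The relations \eqref{outer} hold.
\item[(ii)] The functions $u\mapsto I_q(A,u)$ and $E\mapsto\H^k(A|E)$ are bounded
and upper semicontinuous.
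\item[(iii)] Let $q>0$. If the sets $A_j\in\C^n$ are uniformly bounded and
$\H^n(A_j\triangle A)\to0$, then $I_q(A_j,u)\to I_q(A,u)$. Moreover,
$u\mapsto I_q(A,u)$ is continuous.
\end{itemize}
\end{lemma}

\begin{proof}
The compact sets $A+\epsilon B^n$ decrease to $A$ as $\epsilon\downarrow0$. So their
projections decrease to the projections of $A$, and their sections by a line
decrease to the section of $A$. Dominated convergence gives (i).

For a rotation $\rho$ we have $I_q(A,\rho u)=I_q(\rho^{-1}A,u)$. If $\rho$ is close
to the identity, then $\rho^{-1}A\subset A+\epsilon B^n$. Hence (ii) follows from
(i) and monotonicity; the same argument applies to projections on $k$-dimensional
subspaces.

For (iii), Fubini's theorem gives $\|X_uA_j-X_uA\|_{L^1}\le\H^n(A_j\triangle A)$.
These functions are uniformly bounded and have uniformly bounded supports, so their
$q$-th powers converge in $L^1$ as well. The last statement follows because
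$\H^n(\rho^{-1}A\triangle A)\to0$ as $\rho$ tends to the identity.
\end{proof}

\subsection{Monotone parametrizations}

\begin{lemma}\label{lem param}
\begin{itemize}
\item[(i)] Let $\ell\ge0$ be a Borel function on $\R$ with compact support and
integral $a\in(0,\infty)$. For $0<s<a$, let $x(s)$ be the smallest $x$ with
$\int_{-\infty}^x\ell=s$. Then $x(\cdot)$ is strictly increasing and maps Lebesgue
measure on $(0,a)$ to the measure $\ell\,dx$. Moreover, $\ell(x(s))\,x'(s)=1$ for
almost every $s$.
\item[(ii)] If $y:(0,a)\to\R$ is increasing and $\phi\ge0$ is a Borel function, then
$$
\int_0^a\phi(y(s))\,y'(s)\,ds\le\int_\R\phi\,.
$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $L(x)=\int_{-\infty}^x\ell$. Then $L(x(s))=s$, and $x(s)\le\xi$ if and only
if $s\le L(\xi)$. This proves the first two statements. We have $L'=\ell$ almost
everywhere, and hence also almost everywhere with respect to $\ell\,dx$. So
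$L'(x(s))=\ell(x(s))$ for almost every $s$, and the chain rule gives the last
statement.

(ii) For every interval $J$, the integral of $y'$ over $y^{-1}(J)$ is at most the
length of $J$. So the image of the measure $y'\,ds$ under $y$ is bounded above by
Lebesgue measure.
\end{proof}

\end{document}
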